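\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title{Approximate diagonalization through barycenters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dependence on the dimension in Davies' approximate diagonalization problem. Every complex $n\times n$ contraction lies within $\epsilon$ of a matrix whose eigenvector condition number is at most $4\sqrt n/\epsilon$, and the factor $\sqrt n$ is optimal. This improves the bound $O(n^{3/2}/\epsilon)$ of Banks, Kulkarni, Mukherjee and Srivastava. At the price of a worse dependence on $\epsilon$, we also remove the dimension altogether. The approximants come from barycenters for a logarithmic cost, which we control by analogues of the first and second order balance conditions of Kim and Pass. As an application, operators similar to normal operators with finite spectrum are norm dense in every $\mathrm{II}_1$ factor.
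\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the approximation of an arbitrary matrix by one with a well conditioned basis of eigenvectors.

Diagonalizable matrices are dense, but this says nothing about the quality of the similarity. That quality governs the stability of the spectrum and the error in computing $f(T)$ by diagonalization. It is measured as follows, with $\|\cdot\|$ the operator norm.

\begin{definition}[\bf Eigenvector condition number]
For a complex $n\times n$ matrix $T$, set
$$\kappa(T)=\inf\{\|V\|\,\|V^{-1}\| : V^{-1}TV \text{ is diagonal}\},$$
with $\inf\emptyset=\infty$. For $0<\epsilon<1$, set
$$K_n(\epsilon)=\sup_{\|A\|\le 1}\ \inf_{\|T-A\|\le\epsilon}\kappa(T).$$
\end{definition}

Davies \cite{Da} conjectured, in an equivalent formulation, that $K_n(\epsilon)\le c_n/\epsilon$. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved this, with
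$$K_n(\epsilon)\le 4n^{3/2}(1+1/\epsilon),$$
by adding a Gaussian matrix and using an estimate of \'Sniady \cite{Sn}. Jordan blocks show that the power of $\epsilon$ cannot be lowered uniformly in $n$. Gaussian perturbations also separate the pseudospectrum along a grid, with bounds polynomial in $n$; this is the ``shattering'' of Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS}.

These works leave open the role of the dimension. What is the true order of $c_n$? For fixed $\epsilon$, does $K_n(\epsilon)$ stay bounded as $n\to\infty$? We know of no earlier answer to either question. The second belongs to the approximation theory of block-diagonal operators \cite{DHS}, where uniformity in $n$ can fail: Herrero and Szarek \cite{HSz} found contractions of arbitrarily large size at a fixed distance from all orthogonally reducible matrices.

Our first main result is the {\bf sharp form of Davies' conjecture}, $c_n\asymp\sqrt n$: see {\bf Theorems \ref{thm:upper} and \ref{thm:lower}}. We prove that
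$$K_n(\epsilon)\le \frac{4\sqrt n}{\epsilon}$$
always holds, and that it is optimal up to an absolute constant when $2^{-n/2}\le\epsilon\le c/(\sqrt n\log n)$. Each spectral projection of our approximant has norm at most $4/\epsilon$, whatever the dimension.

Our second main result is {\bf approximate diagonalization independent of the dimension}: see {\bf Theorem \ref{thm:free}}. We show that $\sup_nK_n(\epsilon)<\infty$. The approximant can be given only $O(\epsilon^{-2}\log(2/\epsilon))$ distinct eigenvalues, which is optimal up to the logarithm. For small $\epsilon$ we obtain
$$\frac{c}{\epsilon^2\log(1/\epsilon)}\le\sup_nK_n(\epsilon)\le\exp\big(C\epsilon^{-2}\log^2(2/\epsilon)\big).$$
We do not know whether this supremum is polynomial in $1/\epsilon$.

The method comes from the work of Kim and Pass \cite{KP} on Wasserstein barycenters over Riemannian manifolds, which builds on Agueh and Carlier \cite{AC} and was refined by Ma \cite{Ma}. At a barycenter, the gradients of the potentials average to zero and the average of their Hessians has a sign \cite[Theorem 4.4]{KP}. Each Hessian separately is bounded on the opposite side, so no single one can be large. The barycenter therefore keeps away from every cut locus, and the resulting estimates persist for a continuous family of marginals.

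We run this argument for matrices, with the cost $-\log|\det(T-B)|$. Superharmonicity along complex lines replaces semi-concavity, and the set where $T-B$ is singular replaces the cut locus. The resulting \emph{balance conditions} (Theorem \ref{thm:balance}) do not involve $n$. Finitely many marginals then give the second main result, and a continuous family gives the first. We borrow the mechanism of \cite{KP}, but none of its theorems is needed. Maximizing a product in order to avoid its zeros is also the idea of Ortega-Moreno's proof \cite{OM} of Ball's complex plank theorem \cite{Ba}, and Corollary \ref{cor:plank} can be read as a plank theorem for matrices.

Finally, we give an application to {\bf finite von Neumann algebras: see Theorem \ref{thm:vn}}. In the algebra of all operators on a separable Hilbert space, the Fredholm index obstructs approximation by algebraic operators \cite{Vo}. We show that in the presence of a trace there is no obstruction.

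{\bf Organization of the paper:} Section \ref{sec:prelim} fixes notation and collects two tools. Section \ref{sec:balance} introduces the barycenter and proves the balance conditions. Section \ref{sec:finite} uses finitely many marginals to remove the dimension. Section \ref{sec:cont} uses a continuous distribution to prove the bound $4\sqrt n/\epsilon$, and shows that it is sharp. Section \ref{sec:vn} treats von Neumann algebras.

\section{Notation, definitions and preliminary results}\label{sec:prelim}

\subsection{Notation and assumptions}
\begin{itemize}
\item $M_n$ is the space of complex $n\times n$ matrices, and $\|\cdot\|_F$ is the Frobenius norm. A scalar $z$ is identified with $zI$.
\item $0<\epsilon<1$. The letters $c,C,C_0,C_1$ denote positive absolute constants, as do the constants implicit in $O(\cdot)$.
\item $\langle h\rangle=\frac1{2\pi}\int_0^{2\pi}h(\theta)\,d\theta$, and $\log^+=\max(\log,0)$.
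\item A diagonalizable $T$ is written $T=\sum_{j=1}^k\lambda_jP_j$, with distinct eigenvalues $\lambda_j$ and spectral projections $P_j$. For any function $f$, the matrix $f(T)=\sum_jf(\lambda_j)P_j$ satisfies
\begin{equation}\label{eq:calculus}
\|f(T)\|\le\kappa(T)\max_j|f(\lambda_j)|.
\end{equation}
\end{itemize}

\subsection{Averages over circles}

\begin{lemma}[\bf Two Fourier coefficients]\label{lem:fourier}
For $w\in\C$ and $\theta_0\in\mathbb R$,
$$\big\langle\log|1+we^{i\theta}|\big\rangle=\log^+|w|,\qquad
\big\langle(1-\cos(\theta-\theta_0))\log|1+we^{i\theta}|\big\rangle\ge-\tfrac12 .$$
\end{lemma}
\begin{proof}
For $|w|<1$ we have $\log|1+we^{i\theta}|=\mathrm{Re}\sum_{j\ge1}(-1)^{j+1}w^je^{ij\theta}/j$. The two averages are therefore $0$ and $-\frac12\mathrm{Re}(we^{i\theta_0})$. For $|w|>1$, write $\log|1+we^{i\theta}|=\log|w|+\log|1+\bar w^{-1}e^{i\theta}|$. The case $|w|=1$ follows by continuity in $L^1(d\theta)$.
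\end{proof}

\subsection{Similarity to a normal matrix}

We recall a theorem of Haagerup, which Paulsen extended to general operator algebras.

\begin{theorem}[{\bf Similarity theorem; see \cite{Ha}, \cite[Theorem 9.1]{Pa}}]\label{thm:sim}
Let $\pi$ be a unital, completely bounded homomorphism from a unital $C^*$-algebra to the operators on a Hilbert space. There is an invertible $S$ with $\|S\|\|S^{-1}\|=\|\pi\|_{cb}$ such that $S^{-1}\pi(\cdot)S$ is completely contractive.
\end{theorem}

\begin{lemma}[\bf From spectral projections to $\kappa$]\label{lem:cb}
Let $T\in M_n$ be diagonalizable. If $\sum_j|v^*P_ju|^2\le\Lambda^2$ for all unit vectors $u,v$, then $\kappa(T)\le\Lambda\sqrt n$.
\end{lemma}
\begin{proof}
Define $\pi:\C^k\to M_n$ by $\pi(f)=\sum_jf_jP_j$, and take $S$ from Theorem \ref{thm:sim}. The idempotents $S^{-1}P_jS$ have norm at most one, so they are orthogonal projections. Hence $S^{-1}TS$ is normal, and
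$$\kappa(T)\le\|\pi\|_{cb}=\sup\Big\|\sum_jP_j\otimes F_j\Big\|,$$
the supremum being over all $d$ and all contractions $F_j\in M_d$.

Let $\xi=\sum_au_a\otimes e_a$ and $\zeta=\sum_bv_b\otimes e_b$ be unit vectors in $\C^n\otimes\C^d$. The matrix $G_j=(v_b^*P_ju_a)_{b,a}$ has rank at most $r_j:=\mathrm{rank}\,P_j$, so its trace norm is at most $\sqrt{r_j}\,\|G_j\|_F$. Since $\sum_jr_j=n$,
$$\Big|\zeta^*\Big(\sum_jP_j\otimes F_j\Big)\xi\Big|=\Big|\sum_j\mathrm{tr}(F_j^{\mathsf T}G_j)\Big|\le\sqrt n\Big(\sum_j\|G_j\|_F^2\Big)^{1/2}.$$
By hypothesis, $\sum_j\|G_j\|_F^2\le\Lambda^2\sum_{a,b}\|u_a\|^2\|v_b\|^2=\Lambda^2$.
\end{proof}

\section{The logarithmic barycenter: first and second order balance}\label{sec:balance}

Throughout this section $A\in M_n$, $\delta>0$, and $\Omega$ is a compactly supported probability measure on $M_n$.

\begin{definition}[\bf Logarithmic barycenter]
A barycenter of $\Omega$, anchored at $A$ with scale $\delta$, is a minimizer over $T\in M_n$ of
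$$J(T)=\frac{\|T-A\|_F^2}{\delta^2}-\int\log|\det(T-B)|\,d\Omega(B).$$
\end{definition}

\begin{lemma}[\bf Existence]
A barycenter $T$ exists. For any barycenter, $T-B$ is invertible for $\Omega$-a.e.\ $B$, and $\log^+\|(T-B)^{-1}\|$ is $\Omega$-integrable.
\end{lemma}
\begin{proof}
We have $\log|\det(T-B)|\le n\log(\|T\|+\|B\|)$. Thus $J$ is coercive, and it is lower semi-continuous by Fatou's lemma. It is finite at large scalar matrices, so a minimizer exists and has $J(T)<\infty$. Then $\log|\det(T-B)|$ is integrable, and $\|(T-B)^{-1}\|\le\|T-B\|^{n-1}/|\det(T-B)|$.
\end{proof}

We do not need uniqueness. The next theorem is the basis of all our upper bounds. Its two assertions come from the first Fourier mode and from the mean of $J$ on a circle about $T$. These are the finite-radius counterparts of the gradient and the Laplacian.

\begin{theorem}[\bf First and second order balance]\label{thm:balance}
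Let $T$ be a barycenter. For all unit vectors $u,v$ and all $s>0$,
\begin{align}
&\text{\bf 1st order balance:}&&\|T-A\|\le\sqrt2\,\delta,\label{eq:first}\\
&\text{\bf 2nd order balance:}&&\int\log^+\big(s\,|v^*(T-B)^{-1}u|\big)\,d\Omega(B)\le\frac{s^2}{\delta^2}.\label{eq:second}
\end{align}
\end{theorem}
\begin{proof}
Put $g(B)=v^*(T-B)^{-1}u$ and $x=v^*(T-A)^*u$. For $t\in\C$,
\begin{align*}
\det(T+tuv^*-B)&=\det(T-B)\,(1+tg(B)),\\
\|T+tuv^*-A\|_F^2&=\|T-A\|_F^2+2\,\mathrm{Re}(tx)+|t|^2 .
\end{align*}
The inequality $J(T+tuv^*)\ge J(T)$ therefore reads
\begin{equation}\label{eq:variation}
\int\log|1+tg|\,d\Omega\le\frac{2\,\mathrm{Re}(tx)+|t|^2}{\delta^2}.
\end{equation}
Take $t=se^{i\theta}$. The integrand is bounded above by the integrable function $\log(1+s|g|)$, so we may average in $\theta$ under the integral. The first formula of Lemma \ref{lem:fourier} gives \eqref{eq:second}.

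Next choose $\theta_0$ such that $\mathrm{Re}(e^{i\theta}x)=|x|\cos(\theta-\theta_0)$. Multiply \eqref{eq:variation} by $1-\cos(\theta-\theta_0)\ge0$ and average. The second formula of Lemma \ref{lem:fourier} gives
$$-\frac12\le\frac{s^2-s|x|}{\delta^2}.$$
With $s=\delta/\sqrt2$ this is $|x|\le\sqrt2\,\delta$. Taking the supremum over $u,v$ proves \eqref{eq:first}.
\end{proof}

The integrand in \eqref{eq:second} is nonnegative, so each marginal is controlled in terms of its own weight. Compare \cite[Lemma 5.2]{KP}.

\begin{corollary}[\bf The barycenter avoids the singular sets]\label{cor:plank}
If $T$ is a barycenter and $\Omega(\{B\})\ge p>0$, then $\|(T-B)^{-1}\|\le\delta^{-1}\sqrt{2e/p}$.
\end{corollary}
\begin{proof}
By \eqref{eq:second}, $p\log(s\|(T-B)^{-1}\|)\le s^2/\delta^2$. Take $s=\delta\sqrt{p/2}$.
\end{proof}

\section{Barycenters of finitely many matrices: removing the dimension}\label{sec:finite}

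The goal of this section is the following theorem.

\begin{theorem}[\bf Dimension-free approximate diagonalization]\label{thm:free}
For each $\epsilon$ there is a set $W_\epsilon\subset\C$ of at most $C\epsilon^{-2}\log(2/\epsilon)$ points with the following property. For every $n$ and every $A\in M_n$ with $\|A\|\le1$, there is a diagonalizable $T'$ with spectrum in $W_\epsilon$ such that
$$\|T'-A\|\le\epsilon,\qquad\kappa(T')\le\exp\big(C\epsilon^{-2}\log^2(2/\epsilon)\big).$$
\end{theorem}

From Section \ref{sec:balance} we use only one consequence, stated with generous constants for later use:
\begin{equation}\label{eq:avoid}
\begin{gathered}
\text{for all $\delta>0$ and $z_1,\dots,z_N\in\C$, there is $T$ with}\\
\|T-A\|\le3\delta\quad\text{and}\quad\|(T-z_i)^{-1}\|\le8\sqrt N/\delta\quad(1\le i\le N).
\end{gathered}
\end{equation}
This follows from \eqref{eq:first} and Corollary \ref{cor:plank}, with $\Omega$ giving weight $1/N$ to each $z_iI$.

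The proof of the theorem requires two lemmas. The first is a form of pseudospectral shattering \cite{BGKS} in which $n$ does not appear.

\begin{lemma}[\bf Resolvent bound on a grid]\label{lem:grid}
Let $\|A\|\le1$. Divide the square $[-2,2]^2\subset\C$ into $\ell^2$ equal cells, and let $\Gamma$ be the union of their boundaries. There is $T$ with $\|T-A\|\le\epsilon/2$ and $\|(T-z)^{-1}\|\le C_0\ell/\epsilon^2$ for all $z\in\Gamma$.
\end{lemma}
\begin{proof}
Let $\delta=\epsilon/6$ and $k=\lceil10^4\ell/\delta^2\rceil$. The set $\Gamma$ consists of $2(\ell+1)$ segments of length $4$. Place $k+1$ equally spaced points on each. This gives $N\le8\ell k$ points $z_i$, and every $z\in\Gamma$ is within $2/k$ of one of them.

By \eqref{eq:avoid} there is $T$ with $\|T-A\|\le\epsilon/2$ and $\|(T-z_i)^{-1}\|\le R:=24\sqrt{\ell k}/\delta$. Our choice of $k$ gives $2R/k\le1/2$. By the Neumann series, $\|(T-z)^{-1}\|\le2R\le C_0\ell/\epsilon^2$ on $\Gamma$.
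\end{proof}

The second lemma uses Rota's renorming \cite{Ro}. Related nilpotent approximations are due to Apostol and Salinas \cite{AS}.

\begin{lemma}[\bf Rapidly decaying powers]\label{lem:nil}
Let $Y$ be an operator on a Hilbert space with $\|Y^j\|\le\Lambda\rho^j$ for all $j\ge1$, and let $h$ be an integer with $4^h>1+\Lambda^2$. There are mutually orthogonal projections $F_0,\dots,F_{h-1}$, some possibly zero, with sum $I$ and
$$\Big\|Y-\sum_{a<b}F_aYF_b\Big\|\le8\rho .$$
\end{lemma}
\begin{proof}
Let $H=\sum_{j\ge0}(2\rho)^{-2j}Y^{*j}Y^j$. Then $1\le H\le1+\Lambda^2$ and $Y^*HY=4\rho^2(H-1)$, so $\|H^{1/2}YH^{-1/2}\|\le2\rho$. Let $F_a$ be the spectral projection of $H$ for $[4^a,4^{a+1})$. Then
$$\|F_aYF_b\|\le\|F_aH^{-1/2}\|\cdot2\rho\cdot\|H^{1/2}F_b\|\le4\rho\,2^{b-a}.$$
For fixed $d\ge0$, the operators $F_{b+d}YF_b$ have mutually orthogonal initial spaces and mutually orthogonal ranges. Their sum over $b$ thus has norm at most $4\rho\,2^{-d}$. Summing over $d\ge0$ gives the claim.
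\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:free}]
Apply Lemma \ref{lem:grid} with $\ell=\lceil72/\epsilon\rceil$. The cells have side $\rho=4/\ell\le\epsilon/18$. Since $\|T\|\le3/2$, the spectrum of $T$ lies in the union of the open cells. Number the cells, and let $\omega_i$ be their centers and $Q_i$ the corresponding Riesz projections of $T$.

Let $\mathcal H_i$ be the range of $Q_1+\dots+Q_i$, with $\mathcal H_0=0$, and put $\mathcal E_i=\mathcal H_i\ominus\mathcal H_{i-1}$. Both $T$ and its resolvent are block upper triangular in the orthogonal decomposition $\bigoplus_i\mathcal E_i$. The $i$th diagonal block $T_i$ is similar to the restriction of $T$ to the range of $Q_i$, so its spectrum lies in the $i$th cell. Its resolvent is a compression of that of $T$, and so has norm at most $C_0\ell/\epsilon^2$ on $\Gamma$. Cauchy's formula on the boundary of the cell gives
$$\|(T_i-\omega_i)^j\|\le\frac{4\rho}{2\pi}\,\rho^j\,\frac{C_0\ell}{\epsilon^2}\le\Lambda\rho^j,\qquad\Lambda:=\frac{4C_0}{\epsilon^2}.$$

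Let $h$ be the least integer with $4^h>1+\Lambda^2$, so that $h\le C\log(2/\epsilon)$. Apply Lemma \ref{lem:nil} to $Y_i=T_i-\omega_i$, obtaining projections $F_{i,a}$ in $\mathcal E_i$. Define $T'$ by keeping the off-diagonal blocks of $T$ and replacing each $T_i$ with
$$\sum_{a=0}^{h-1}\Big(\omega_i+\frac{a\rho}{2h}\Big)F_{i,a}+\sum_{a<b}F_{i,a}Y_iF_{i,b}.$$
Then $\|T'-A\|\le\epsilon/2+8\rho+\rho/2\le\epsilon$.

Let $W_\epsilon$ consist of the $m=\ell^2h\le C\epsilon^{-2}\log(2/\epsilon)$ points $\omega_i+a\rho/(2h)$. They depend only on $\epsilon$, have modulus at most $3$, and are at mutual distance at least $\rho/(2h)$. Order the pairs $(i,a)$ lexicographically. Then $T'$ is block upper triangular, with these points as its scalar diagonal blocks. Hence $\prod_{w\in W_\epsilon}(T'-w)=0$, and $T'=\sum_wwP_w$ with the complementary idempotents
$$P_w=\prod_{w'\ne w}\frac{T'-w'}{w-w'},\qquad\|P_w\|\le\Big(\frac{10h}{\rho}\Big)^{m}.$$

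Finally let $S=(\sum_wP_w^*P_w)^{1/2}$. For every vector $\xi$,
$$\frac{\|\xi\|^2}{m}\le\|S\xi\|^2\le m\max_w\|P_w\|^2\,\|\xi\|^2 .$$
Since $S^2P_w=P_w^*P_w$ is self-adjoint, so is $SP_wS^{-1}$. Thus $ST'S^{-1}$ is normal, and
$$\kappa(T')\le\|S\|\|S^{-1}\|\le m(10h/\rho)^m\le\exp\big(C\epsilon^{-2}\log^2(2/\epsilon)\big).\qedhere$$
\end{proof}

\begin{remark}[\bf The number of eigenvalues]
Let $A$ be a diagonal contraction with at least $c\epsilon^{-2}$ eigenvalues at mutual distance greater than $2\epsilon$. By the Bauer--Fike theorem and continuity, every matrix within $\epsilon$ of $A$ has an eigenvalue within $\epsilon$ of each of them. So the size of $W_\epsilon$ is optimal up to the logarithm.
\end{remark}

\section{Barycenters of a continuous distribution: the sharp bound}\label{sec:cont}

\subsection{Upper bound on the condition number}

We now spread $\Omega$ over a disc of scalars. Letting $s\to0$ in the second order balance then detects the residues of the resolvent.

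\begin{theorem}[\bf Davies' conjecture with constant $4\sqrt n$]\label{thm:upper}
Let $A\in M_n$ with $\|A\|\le1$. There is a diagonalizable $T$ with $\|T-A\|\le\epsilon$ whose spectral projections satisfy
\begin{equation}\label{eq:square}
\sum_j|v^*P_ju|^2\le\frac{16}{\epsilon^2}\qquad\text{for all unit vectors }u,v.
\end{equation}
In particular, $\|P_j\|\le4/\epsilon$ for every $j$, and $\kappa(T)\le4\sqrt n/\epsilon$.
\end{theorem}
\begin{proof}
Let $\Omega$ be the law of $zI$, with $z$ uniform in the disc $\mathbb D=\{|z|<2\}$. Let $T$ be a barycenter anchored at $A$ with scale $\delta=\epsilon/\sqrt2$. By \eqref{eq:first}, $\|T-A\|\le\epsilon$, so the spectrum of $T$ lies in $\mathbb D$. Fix unit vectors $u,v$. By \eqref{eq:second}, the rational function $g(z)=v^*(T-z)^{-1}u$ satisfies
\begin{equation}\label{eq:area}
\frac1{4\pi}\int_{\mathbb D}\log^+(s|g(z)|)\,d^2z\le\frac{2s^2}{\epsilon^2}\qquad(s>0).
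\end{equation}

Suppose $g$ had a pole of order at least two. For small $s$, the set $\{s|g|\ge e\}\cap\mathbb D$ would have area at least a fixed multiple of $s$, contradicting \eqref{eq:area}. As $u,v$ are arbitrary, the resolvent has only simple poles, and so $T$ is diagonalizable.

Write $g(z)=\sum_ja_j/(\lambda_j-z)$ with $a_j=v^*P_ju$, and fix $0<\sigma<1$. Near $\lambda_j$ we have $|g(z)|\ge\sigma|a_j|/|z-\lambda_j|$. For small $s$, the discs about $\lambda_j$ of radius $s\sigma|a_j|$ are disjoint and lie in these neighbourhoods and in $\mathbb D$. Since $\int_{|z|<r}\log(r/|z|)\,d^2z=\pi r^2/2$, inequality \eqref{eq:area} gives
$$\frac{s^2\sigma^2}{8}\sum_j|a_j|^2\le\frac{2s^2}{\epsilon^2}.$$
Letting $\sigma\to1$ proves \eqref{eq:square}. The bound on $\kappa(T)$ follows from Lemma \ref{lem:cb}.
\end{proof}

\subsection{Optimality of the factor $\sqrt n$}

The bound in Lemma \ref{lem:cb} is nearly attained when about $n$ residues of one entry of the resolvent all have size $\Lambda/\sqrt n$. We arrange this, stably under perturbation, by coupling a long shift to a lattice of small Jordan blocks.

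\begin{theorem}[\bf Matching lower bound]\label{thm:lower}
There is $c>0$ with the following property. If $n\ge54$ and $2^{-n/2}\le\epsilon\le c/(\sqrt n\log n)$, then there is $A\in M_n$ with $\|A\|\le1$ such that
$$\kappa(T)\ge\frac{c\sqrt n}{\epsilon}\qquad\text{whenever }\|T-A\|\le\epsilon .$$
\end{theorem}
\begin{proof}
Put $L=\lfloor\sqrt{n/6}\rfloor\ge3$, $d=n-3L^2\ge n/2$ and $\rho=1/(16L)$. Let $\gamma\in(0,1/4]$ be a small absolute constant, fixed at the end, and set $\eta=2\epsilon/\gamma^2$. If $c$ is small enough in terms of $\gamma$, the hypotheses give
\begin{equation}\label{eq:eta}
2^{-d}\le\gamma^2\eta,\qquad\eta\log L\le\rho .
\end{equation}

{\bf The lattice.} Let $\omega$ run over the $L^2$ points $4\rho(a+ib)$, with integers $0\le a,b<L$. The circles $\Gamma_\omega=\{|z-\omega|=\rho\}$ bound disjoint discs in $\{|z|\le1/2\}$. Let $E\in M_3$ be the nilpotent matrix with $Ef_3=f_2$, $Ef_2=f_1$, $Ef_1=0$, where $f_1,f_2,f_3$ is the standard basis. Define
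$$D=\bigoplus_\omega(\omega+\rho E),\qquad x=\bigoplus_\omega f_3,\qquad y=\bigoplus_\omega f_1,\qquad R_D=(z-D)^{-1}.$$
The blocks of $R_D$ are $\sum_{j=0}^2\rho^jE^j(z-\omega)^{-j-1}$. Hence
$$y^*R_Dx=\frac{q(z)}{\rho},\qquad q(z):=\sum_\omega\Big(\frac{\rho}{z-\omega}\Big)^3 .$$

From now on $z$ lies on one of the circles. Each block then has norm at most $3/|z-\omega|$. Comparing with the lattice sums of $|a+ib|^{-3}$ and $|a+ib|^{-2}$, we find
\begin{equation}\label{eq:lattice}
|q|\le C,\qquad\|R_D\|\le\frac3\rho,\qquad\|R_Dx\|+\|y^*R_D\|\le\frac{C\sqrt{\log L}}{\rho}.
\end{equation}
We take $\gamma$ small enough that $\gamma|q|\le1/4$.

{\bf The shift.} For $|w|\le1$ define $Z_w\in M_d$ by $Z_we_j=e_{j+1}$ for $j<d$ and $Z_we_d=we_1$. Then $\|Z_w\|\le1$ and $Z_w^d=w$. If $z^d\ne w$, then $(z-Z_w)^{-1}=(z^d-w)^{-1}\sum_{j<d}z^jZ_w^{d-1-j}$, and so
\begin{equation}\label{eq:shift}
e_d^*(z-Z_w)^{-1}e_1=\frac1{z^d-w},\qquad\|(z-Z_w)^{-1}\|\le\frac2{|z^d-w|}.
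\end{equation}

{\bf The coupling.} Let $\beta=\sqrt{\gamma\eta\rho}$ and
$$A_0=\begin{pmatrix}Z_\eta&\beta e_1y^*\\ \beta xe_d^*&D\end{pmatrix},\qquad\|A_0\|\le1+\beta L\le2 .$$
The Schur complement of $z-D$ in $z-A_0$ is $z-Z_w$, where $w=\eta(1+\gamma q(z))$. By \eqref{eq:eta}, $|z^d|\le\gamma^2\eta$, so $|z^d-w|\ge\eta/2$. Thus $R_Z=(z-Z_w)^{-1}$ exists and has norm at most $4/\eta$, and
$$(z-A_0)^{-1}=\begin{pmatrix}R_Z&\beta R_Ze_1y^*R_D\\ \beta R_Dxe_d^*R_Z&R_D+\beta^2R_Dxe_d^*R_Ze_1y^*R_D\end{pmatrix}.$$
By \eqref{eq:eta} and \eqref{eq:lattice}, $\beta\|R_Dx\|$ and $\beta\|y^*R_D\|$ are at most $C$, and $\|R_D\|\le3/\eta$. Therefore $\|(z-A_0)^{-1}\|\le C_1/\eta$, with $C_1$ independent of $\gamma$. Moreover, by \eqref{eq:shift},
$$\eta\,e_d^*(z-A_0)^{-1}e_1=-\frac1{1+\gamma q-z^d/\eta}=-1+\gamma q+O(\gamma^2).$$

{\bf Perturbations.} Let $\|T_0-A_0\|\le\gamma^2\eta$, and assume $C_1\gamma^2\le1/2$. By the Neumann series, $T_0$ has no eigenvalue on the circles, and there its resolvent differs from that of $A_0$ by at most $2C_1^2\gamma^2/\eta$. So we still have
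$$\eta\,e_d^*(z-T_0)^{-1}e_1=-1+\gamma q(z)+O(\gamma^2).$$
We may assume that $T_0$ is diagonalizable. Let $f(z)=((z-\omega)/\rho)^2$ on the disc bounded by $\Gamma_\omega$, and $f=0$ outside these discs. Then $|f|\le1$. On each circle,
$$\frac1{2\pi i}\oint_{\Gamma_\omega}f\,dz=0,\qquad\frac1{2\pi i}\oint_{\Gamma_\omega}fq\,dz=\rho .$$
Summing Cauchy's formula over the circles gives
$$e_d^*f(T_0)e_1=\frac{L^2\rho}{\eta}\big(\gamma+O(\gamma^2)\big).$$
Now fix $\gamma$ so small that the error term is at most $\gamma/2$ in modulus. By \eqref{eq:calculus},
$$\kappa(T_0)\ge\frac{\gamma L}{32\eta}=\frac{\gamma^3L}{64\epsilon}.$$
The theorem follows with $A=A_0/2$ and $T_0=2T$, since $2\epsilon=\gamma^2\eta$.
\end{proof}

\begin{corollary}[\bf The optimal constant]
The smallest $c_n$ such that $K_n(\epsilon)\le c_n/\epsilon$ for all $\epsilon$ satisfies $c\sqrt n\le c_n\le4\sqrt n$. Moreover, $\sup_nK_n(\epsilon)\ge c/(\epsilon^2\log(1/\epsilon))$ for all small $\epsilon$.
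\end{corollary}
\begin{proof}
For large $n$ the range of $\epsilon$ in Theorem \ref{thm:lower} is nonempty, and for the remaining $n$ we use $c_n\ge1$. For the second claim, apply Theorem \ref{thm:lower} with $n$ the integer part of a small constant times $(\epsilon\log(1/\epsilon))^{-2}$.
\end{proof}

\section{Diagonalizable operators in finite von Neumann algebras}\label{sec:vn}

Since Theorem \ref{thm:free} does not involve the dimension, it is natural to try it in continuous dimension. Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$; any $\mathrm{II}_1$ factor is an example.

We use the following facts from Haagerup and Schultz \cite[Section 2]{HS}.
\begin{itemize}
\item The affiliated operators $T$ with $\tau(\log^+|T|)<\infty$ form an algebra $\cM^\Delta$ containing $L^1(\cM,\tau)$.
\item The Fuglede--Kadison determinant $\Delta(T)=\exp\tau(\log|T|)$ is multiplicative on $\cM^\Delta$. If $\Delta(T)>0$, then $T^{-1}\in\cM^\Delta$.
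\item Suppose $Z\in\cM^\Delta$ and $Z=Zp$ for a projection $p\in\cM$. Then
\begin{equation}\label{eq:brown}
\log\Delta(1+tZ)=\int\log|1+tw|\,d\nu(w)\qquad(t\in\C)
\end{equation}
for a positive measure $\nu$ of mass $\tau(p)$ which integrates $\log^+|w|$. Indeed, $1+tZ$ is triangular with respect to $p$, and $\nu$ is $\tau(p)$ times the Brown measure of $pZp$ in $p\cM p$.
\end{itemize}

\begin{theorem}[\bf Norm density of diagonalizable operators]\label{thm:vn}
Let $A\in\cM$ with $\|A\|\le1$. There are $T'\in\cM$ and an invertible $S\in\cM$ such that $\|T'-A\|\le\epsilon$, the operator $ST'S^{-1}$ is normal with spectrum in the finite set $W_\epsilon$, and
$$\|S\|\|S^{-1}\|\le\exp\big(C\epsilon^{-2}\log^2(2/\epsilon)\big).$$
\end{theorem}
\begin{proof}
Once \eqref{eq:avoid} is known, Section \ref{sec:finite} uses only algebraic operations, norm limits, range projections and functional calculus. All of these stay within $\cM$, so it suffices to prove \eqref{eq:avoid} in $\cM$. A barycenter is no longer provided by compactness, and we use an approximate one.

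On $L^1(\cM,\tau)$ consider
$$J(T)=\frac{\|T-A\|_2^2}{\delta^2}-\frac1N\sum_{i=1}^N\log\Delta(T-z_i),$$
with $J=+\infty$ outside $L^2$. It is finite at large scalars, and bounded below because $\Delta(T)\le\|T\|_2$. It is also lower semi-continuous. Indeed, the $L^2$ norm is lower semi-continuous on $L^1$, and $\log\Delta(T)=\inf_{r>0}\tau(\log(|T|+r))$ is an infimum of $L^1$-continuous functions. By Ekeland's principle \cite{Ek}, there is $T$ with $J(T)<\infty$ and
$$J(T+Y)\ge J(T)-\frac{\|Y\|_1}{\delta\sqrt N}\qquad\text{for all }Y\in L^1 .$$

Take $Y=tUp$, with $t=se^{i\theta}$, $U\in\cM$ unitary and $p\in\cM$ a projection. With $Z_i=(T-z_i)^{-1}Up$, we obtain the analogue of \eqref{eq:variation}:
\begin{equation}\label{eq:vnvar}
\frac1N\sum_i\log\Delta(1+tZ_i)\le\frac{2\,\mathrm{Re}\big(t\,\tau((T-A)^*Up)\big)+s^2\tau(p)}{\delta^2}+\frac{s\,\tau(p)}{\delta\sqrt N}.
\end{equation}
Each term on the left has the form \eqref{eq:brown}. Recall also that, as $\cM$ is finite, polar decompositions can be taken with a unitary factor.

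{\bf First order balance.} Write $T-A=U|T-A|$, and let $p$ be the spectral projection of $|T-A|$ for $(3\delta,\infty)$. Then $\tau((T-A)^*Up)\ge3\delta\,\tau(p)$. Take $s=\delta$, multiply \eqref{eq:vnvar} by $1-\cos\theta$, and average. Lemma \ref{lem:fourier} gives
$$-\tfrac12\tau(p)\le(-3+1+1)\,\tau(p).$$
So $p=0$, that is, $\|T-A\|\le3\delta$.

{\bf Second order balance.} Fix $i$ and take $s=\delta/\sqrt N$. Write $T-z_i=U|T-z_i|$, and let $p$ be the spectral projection of $|T-z_i|$ for $[0,s/8]$. Then $Z_i=|T-z_i|^{-1}p$ is positive, and
$$\big\langle\log\Delta(1+tZ_i)\big\rangle=\tau\big(\log^+(sZ_i)\big)\ge\tau(p)\log8 .$$
The other terms on the left of \eqref{eq:vnvar} have nonnegative averages, by Lemma \ref{lem:fourier}. Averaging \eqref{eq:vnvar} thus gives $\tau(p)\log8\le2\tau(p)$. As $\log8>2$, we get $p=0$, that is, $\|(T-z_i)^{-1}\|\le8\sqrt N/\delta$. This proves \eqref{eq:avoid}.
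\end{proof}

An operator on a separable Hilbert space is \emph{block-diagonal} if it is an orthogonal direct sum of finite matrices. The \emph{quasidiagonal} operators are the norm limits of these. Taking $\cM=\prod_kM_{n_k}$, or applying Theorem \ref{thm:free} to each block, we obtain the following.

\begin{corollary}[\bf Quasidiagonal operators]
Every quasidiagonal operator is a norm limit of block-diagonal algebraic operators. These can be chosen similar to normal operators with finite spectrum.
\end{corollary}

\end{document}
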